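\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\title{Classification of stationary walks invariant under Pitman's transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\pr{\mathbb{P}}
\newcommand\ex{\mathbb{E}}
\newcommand\ind{\boldsymbol{1}}
\newcommand\cp{\mathcal{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cX{\mathcal{X}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\hO{\widehat{\Omega}}
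\newcommand\hmu{\widehat{\mu}}
\newcommand\hth{\widehat{\theta}}

\begin{document}
\def\thefootnote{{}}
\maketitle

\begin{abstract}
Let $S=\{S_x\}_{x\in\Z}$ be a walk with stationary $\pm1$ increments and positive
drift. Pitman's transformation
\[
 \cp(S)(x)=2\max_{y\le x}S_y-S_x,\quad x\in\Z,
\]
acts on the increments as the box-ball system. We describe all laws that it
preserves. They are built from their soliton components one size at a time, and
each new component is coupled to the earlier ones only through a distal system.
It follows that an invariant law that is weakly mixing in space is weakly mixing
in time, and that weakly mixing components must be independent. We disprove the
conjecture of Ferrari, Nguyen, Rolla and Wang that spatial mixing alone forces
independence. Finally, we prove convergence to equilibrium: if the components of
an ergodic walk are Kolmogorov processes, then, however they are coupled, the
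iterates of $\cp$ converge in law to the walk in which these components are
independent.
\footnote{{\itshape Keywords and Phrases}: Pitman's transformation; box-ball
system; invariant measure; distal system}
\footnote{{\itshape MSC 2020 Subject Classifications}: Primary 60G10, 37B15;
Secondary 37A25, 37K40}
\end{abstract}

\section{Introduction and main results}\label{s:intro}

Pitman's transformation reflects a path in its running maximum. It carries
Brownian motion to the three-dimensional Bessel process \cite{pit}, and it lies
behind many other identities in law; a recent instance is Hariya's description
\cite{har} of the time reversal of Bessel bridges. On the whole line, it may leave
the law of the increments unchanged. This happens for Brownian motion with positive
drift \cite{hw}, and for walks with positive drift whose $\pm1$ increments form a
Markov chain \cite{hmo}. Each of these results starts from a particular process.
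Here we take up the converse problem for walks with stationary $\pm1$ increments:
to find all laws that are preserved.

On such walks, the transformation is the box-ball system of Takahashi and Satsuma
\cite{ts}. Croydon, Kato, Sasada and Tsujimoto \cite{ckst} expressed invariance
and ergodicity in terms of the current through the origin and verified them in
several examples. Among their open questions is a complete characterization of the
invariant and ergodic measures. Ferrari, Nguyen, Rolla and Wang \cite{fnrw}
decomposed a configuration into components, one for each soliton size, and proved
that independent stationary components give an invariant law; see also \cite{fg},
and \cite{abfg} for a continuous version of the decomposition. They noted that
other invariant laws exist, and conjectured that an invariant law that is mixing in
space has independent and mixing components. Away from equilibrium, the evolution
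of the soliton densities is known \cite{cs1}, but, as is pointed out there, these
densities do not determine the local law.

For $\eta\in\{0,1\}^{\Z}$, where $\eta_x=1$ means that the box $x$ holds a ball, let
$S$ be the walk with $S_0=0$ and $S_x-S_{x-1}=1-2\eta_x$. The box $x$ is a
\emph{record} if $S_x>S_y$ for all $y<x$. The increments of
$\cp(S)(x):=2\max_{y\le x}S_y-S_x$ encode the configuration $T\eta$ given by
\begin{equation}\label{e:T}
 (T\eta)_x:=\begin{cases}0,&\text{$x$ is a record},\\
 1-\eta_x,&\text{otherwise}.\end{cases}
\end{equation}
Let $\Omega$ be the set of $\eta$ for which $S_x/x$ has a positive limit as
$|x|\to\infty$. This limit is the density of records, and it is the same for $S$
and $\cp(S)$. Thus $T$ maps $\Omega$ to itself, and it commutes with the shift
$(\theta\eta)_x:=\eta_{x+1}$. By an \emph{equilibrium law} we mean a probability
measure on $\Omega$ that is invariant under $\theta$ and $T$ and is ergodic for the
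pair. Every law on $\Omega$ invariant under both maps is a mixture of equilibrium
laws. For a stationary (that is, $\theta$-invariant) law $\mu$ on $\Omega$, we denote
by $\hmu$ the law $\mu$ conditioned on $0$ being a record.

We next recall the components. Let $\hO$ be the set of configurations for which $0$
is a record and the set of records is unbounded in both directions. Call $x$ a
\emph{slot} if $\eta_x=\eta_{x-1}$; every record is a slot. For $\eta\in\hO$, number
the slots from left to right, with the origin numbered $0$, and let $\Psi\eta\in\hO$
be the sequence of their values. In other words, $\Psi$ shortens every run by one.
With $g_i$ the number of boxes strictly between the slots $i$ and $i+1$, the first
component of $\eta$ is
\begin{equation}\label{e:comp}
 \zeta_1(i):=\lfloor g_i/2\rfloor,\quad i\in\Z.
\end{equation}
The $k$th \emph{component} $\zeta_k$ is the first component of $\Psi^{k-1}\eta$; it
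counts the solitons of size $k$. The \emph{array} $\zeta=(\zeta_k)_{k\ge1}$
determines $\eta$. The map $\Psi$ is a form of the $10$-elimination of \cite{mit},
and $\zeta$ is the slot decomposition of \cite{fnrw}; see \cite{msss,sud} for the
equivalence of the constructions.

An ergodic system is an \emph{isometric extension} of one of its factors if it is a
skew product over that factor by translations of a homogeneous space of a compact
group. It is \emph{distal} if it is obtained from the trivial system by isometric
extensions and increasing limits, and is of \emph{height} at most $n$ if $n$
isometric extensions suffice. Height at most one means a rotation of a compact
abelian group. Every ergodic system has a maximal distal factor, which is trivial
exactly when the system is weakly mixing. Our first result is the following.

\begin{thm}\label{t:main}
Let $\mu$ be an equilibrium law.
\begin{enumerate}[(i)]
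\item The action of $\theta$ on the $\sigma$-field $\cI$ of $T$-invariant events is
distal. If there are a.s.\ no solitons of size greater than $K\ge1$, then its height
is at most $K-1$.
\item Under $\hmu$, each component $\zeta_k$ is stationary and ergodic. Given its own
maximal distal factor, $\zeta_k$ is independent of $(\zeta_j)_{j>k}$, and it is also
independent of $(\zeta_j)_{j<k}$.
\end{enumerate}
\end{thm}

The bound on the height is attained; see Remark~\ref{r:sharp}. Two consequences of
the theorem are free of any reference to distality.

\begin{cor}\label{c:wm}
Let $\mu$ be a stationary ergodic law on $\Omega$ that is invariant under $T$. Then
$\mu$ is weakly mixing for $T$ if and only if it is weakly mixing for $\theta$.
\end{cor}

\begin{cor}\label{c:ind}
If every component of an equilibrium law is weakly mixing, then the components are
independent.
\end{cor}

Corollary~\ref{c:ind} is the independence conjectured in \cite{fnrw}, with the mixing
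hypothesis weakened and moved from the configuration to the components. It has to be
moved, because both conclusions of the original conjecture fail.

\begin{prop}\label{p:counter}
There is an equilibrium law under which $\eta$ is a function of an irreducible
aperiodic Markov chain with six states, and hence is exponentially mixing, but whose
components are not independent and whose first component is not weakly mixing.
\end{prop}

Now let $\mu$ be any stationary ergodic law on $\Omega$, not necessarily invariant
under $T$. For each $k$, the empirical measure
$n^{-1}\sum_{0\le i<n}\delta_{\theta^i\zeta_k}$ converges $\hmu$-a.s.\ to a stationary
ergodic law $\lambda_k$, which we call the $k$th \emph{component law} of $\mu$.

\begin{thm}\label{t:conv}
Let $\mu$ be a stationary ergodic law on $\Omega$ whose component laws $\lambda_k$ are
weakly mixing. Then there is a unique equilibrium law $\mu^*$ whose components are
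independent with laws $\lambda_k$, and the following hold.
\begin{enumerate}[(i)]
\item $T^n\mu$ converges weakly to $\mu^*$ as $n\to\infty$ along a set of density one.
\item If every $\lambda_k$ has the Kolmogorov property, then the whole sequence
$T^n\mu$ converges weakly to $\mu^*$.
\end{enumerate}
The hypothesis of \textup{(ii)} holds for every stationary ergodic Markov chain of
finite order in which the density of balls is less than $1/2$ and arbitrarily long
runs of empty boxes occur.
\end{thm}

Nothing is assumed here about the dependence between different components.

All these results come from a parametrization of the equilibrium laws. Let $\cX$ be
the space of all arrays $\zeta=(\zeta_k(i))_{k\ge1,\,i\in\Z}$ of nonnegative integers.
Define $N_k:\Z\to\Z$ by $N_k(0)=0$ and $N_k(i+1)-N_k(i)=\zeta_k(i)$. We call a
sequence of integers $c=(c_k)_{k\ge0}$ a \emph{move} for $\zeta$ if
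\begin{equation}\label{e:move}
 c_{k-1}-2c_k+c_{k+1}=2N_k(c_k),\quad k\ge1,
\end{equation}
and we then put $c\cdot\zeta:=(\theta^{c_k}\zeta_k)_{k\ge1}$. Any two consecutive
terms of a move may be prescribed, and they determine it. For $k\ge0$, let
$U_k\zeta$ and $V_k\zeta$ be the results of the moves with $(c_k,c_{k+1})=(1,0)$ and
$(0,1)$, respectively. For $k\ge1$, these maps act on $(\zeta_1,\dots,\zeta_k)$
without reference to the other components. Let $\cJ_k$ be the $\sigma$-field of
$U_k$-invariant events that depend only on $(\zeta_1,\dots,\zeta_k)$.

\begin{thm}\label{t:class}\leavevmode
\begin{enumerate}[(i)]
\item The map that sends $\mu$ to the law $\nu$ of the array under $\hmu$ is a
bijection from the equilibrium laws onto the probability measures on $\cX$ that are
invariant and ergodic for the pair $U_0,V_0$ and satisfy
\begin{equation}\label{e:mom}
 \sum_{k\ge1}k\alpha_k<\infty,\qquad \alpha_k:=\int\zeta_k(0)\,d\nu.
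\end{equation}
\item A probability measure $\nu$ on $\cX$ is invariant and ergodic for $U_0,V_0$ if
and only if $\zeta_1$ is stationary and ergodic and, for every $k\ge1$,
\begin{enumerate}[(a)]
\item $\zeta_{k+1}$ is independent of $(\zeta_1,\dots,\zeta_k)$ given $\cJ_k$;
\item on $\cJ_k\vee\sigma(\zeta_{k+1})$, the map $V_k$ preserves $\nu$ and is ergodic.
\end{enumerate}
\item For every $\nu$ as in \textup{(i)}, the system $(\cJ_k,V_k)$ is distal of height
at most $k-1$.
\end{enumerate}
\end{thm}

Since $V_k$ acts on $\zeta_{k+1}$ as the shift, the theorem gives the following
recipe. Choose any stationary ergodic $\zeta_1$. Having built
$(\zeta_1,\dots,\zeta_k)$, choose any stationary ergodic $\zeta_{k+1}$ and any ergodic
joining of it with the distal system $(\cJ_k,V_k)$, and extend by (a). Subject to
\eqref{e:mom}, this produces every equilibrium law exactly once. The laws constructed
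in \cite{fnrw} correspond to product joinings. We leave two points open: whether the
distal systems that occur are always inverse limits of nilsystems, and whether the
averages of $T^n\mu$ converge when the component laws are not weakly mixing.

The fact that the dynamics shifts each component is known \cite{fnrw}, and
\eqref{e:move} is a differenced form of the formula for the number of slots, in which
each size is usually expressed through the larger ones. The interplay between $\Psi$
and $T$ is used in \cite{mit,sud,oss}. Our starting point is that \eqref{e:move} can be
solved in both directions from any pair of consecutive sizes, so that the records in
space-time carry infinitely many $\Z^2$-actions with the same orbits. From there we
reach distality by adapting Furstenberg's treatment of diagonal measures \cite{fur}.

Section~\ref{s:class} establishes Theorem~\ref{t:class}. Theorem~\ref{t:main}, its
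corollaries and Proposition~\ref{p:counter} are proved in Section~\ref{s:main}, and
Theorem~\ref{t:conv} in Section~\ref{s:conv}. Two combinatorial lemmas are proved in
the Appendix.

Sequence spaces carry the product topology. A factor is an invariant
sub-$\sigma$-field, and $\sigma$-fields are compared modulo null sets once a measure is
fixed. We use the following classical facts about an invertible ergodic system with
transformation $\tau$. The first two are due to Furstenberg \cite{fur} and Zimmer
\cite{zim}, and the third goes back to Pinsker; see \cite[Chapters~9, 10 and~18]{gla}.
\begin{enumerate}
\item[(F1)] If a factor $\cB$ is not an isometric extension of a factor
$\cB'\subset\cB$, then there is a nonzero bounded real $\cB$-measurable $f$ such that
\[
 \frac1n\sum_{j=1}^n\ex\bigl|\ex[f\cdot(f\circ\tau^j)\mid\cB']\bigr|\to0.
\]
\item[(F2)] If $\cZ$ and $\cB$ are factors and $\cB$ is distal, then they are
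independent given the maximal distal factor of $\cZ$.
\item[(F3)] If $f$ takes finitely many values, then
$\bigcap_{L}\sigma(f\circ\tau^j,\,j\le-L)$ is independent of every factor with the
Kolmogorov property.
\end{enumerate}

\section{Proof of Theorem~\ref{t:class}}\label{s:class}

We first show that passing from one record to another in space-time is a move. This
gives part (i) of the theorem. The other two parts concern moves alone.

\subsection{Records in space and time}

The word between two consecutive records is called an \emph{excursion}. It is either
empty or has as many $1$'s as $0$'s, with at least as many $1$'s as $0$'s in every
prefix. We number the records of $\eta\in\hO$ from left to right, the origin being
record $0$. The values of $\eta$ alternate between two consecutive slots, so that
\begin{equation}\label{e:gap}
 g_i=2\zeta_1(i)+\ind\{(\Psi\eta)_i\ne(\Psi\eta)_{i+1}\}.
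\end{equation}

\begin{lem}\label{l:bij}
The map $\Psi$ acts on each excursion separately and carries the records of $\eta$
onto those of $\Psi\eta$. The map $\eta\mapsto\zeta$ is a bijection from $\hO$ onto the
set of arrays with $\sum_k\zeta_k(i)<\infty$ for all $i$. For $m\le0\le m'$, the
excursions of $\Psi^K\eta$ between the records $m$ and $m'$ are all empty if and only if
\begin{equation}\label{e:zero}
 \zeta_k(i)=0\quad\text{for all $k>K$ and $m\le i<m'$}.
\end{equation}
In that case, the corresponding excursions of $\eta$ are given by a locally constant
function of $(\zeta_1,\dots,\zeta_K)$.
\end{lem}

An \emph{orbit} is a sequence $\eta^t=T^t\eta$, $t\ge0$, in which each configuration has
records unbounded in both directions. Every $\eta\in\Omega$ generates an orbit. We say
that $(x,t)$ is a record if $x$ is a record of $\eta^t$; the \emph{array seen from}
$(x,t)$ is then the array of $\theta^x\eta^t$.

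\begin{lem}\label{l:step}
For every orbit there is an integer-valued function $b$, unique up to an additive
constant, such that
\begin{equation}\label{e:b}
\begin{split}
 b(x,t)-b(x-1,t)&=\ind\{\text{$x$ is a slot of $\eta^t$}\},\\
 b(x,t+1)-b(x,t)&=-\ind\{\text{$x$ is a record of $\eta^t$}\}.
\end{split}
\end{equation}
Give the slot $x$ of $\eta^t$ the number $b(x,t)$, and use this numbering to index
$\Psi\eta^t$ and the first component of $\eta^t$. Then $(\Psi\eta^t)_{t\ge0}$ is an
orbit, and the first component does not depend on $t$.
\end{lem}

Both lemmas are versions of known facts \cite{fnrw,mit,sud}; short proofs are included
in the Appendix. Note that if $(x,t)$ is a record, then
$\eta^{t+1}_x=\eta^{t+1}_{x+1}=0$ by \eqref{e:T}. Hence, by \eqref{e:b},
\begin{equation}\label{e:next}
 \text{$x+1$ is a slot of $\eta^{t+1}$}\quad\text{and}\quad b(x+1,t+1)=b(x,t).
\end{equation}

\begin{prop}\label{p:move}
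Let $\zeta$ and $\zeta'$ be the arrays seen from two records $(x,t)$ and $(x',t')$ of an
orbit. Then $\zeta'=c\cdot\zeta$, where $c$ is the move for $\zeta$ with
\[
 c_0=x'-x,\qquad c_1=b(x',t')-b(x,t).
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:step} repeatedly. We obtain orbits $(\Psi^k\eta^t)_{t\ge0}$ and
components $z_k$ that do not depend on $t$. If $y_k$ and $y_k'$ are the positions of the
two records in the $k$th orbit, then $\zeta_k=\theta^{y_k}z_k$ and
$\zeta'_k=\theta^{y'_k}z_k$. It remains to check \eqref{e:move} for $c_k:=y_k'-y_k$. We
may take $k=1$, since the general case is this case for the $(k-1)$th orbit.

Let $\widetilde b$ be the function \eqref{e:b} of the orbit $(\Psi\eta^t)$, and choose $Z$
with $Z(y+1)-Z(y)=z_1(y)$. For a slot $u$ of $\eta^s$ with number $y$, set
\[
 D(u,s):=u-2y+\widetilde b(y,s)-2Z(y).
\]
Put $\varepsilon=\ind\{(\Psi\eta^s)_y\ne(\Psi\eta^s)_{y+1}\}$. When we pass to the next
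slot, $u$ increases by $1+2z_1(y)+\varepsilon$ in view of \eqref{e:gap}, and
$\widetilde b$ increases by $1-\varepsilon$. Therefore $D(u,s)$ does not depend on $u$. Now
take $u$ to be a record of $\eta^s$. Then $y$ is a record of $\Psi\eta^s$, so
$\widetilde b(y,s+1)=\widetilde b(y,s)-1$, and \eqref{e:next} gives $D(u+1,s+1)=D(u,s)$.
Thus $D$ is constant. The equality $D(x',t')=D(x,t)$ is \eqref{e:move} with $k=1$.
\end{proof}

When $t=t'$, this proof uses one configuration only, so it applies to every
$\eta\in\hO$. Let $\hth:\hO\to\hO$ be the shift to the next record, and let $\ell_k$ be
the position of record $1$ in $\Psi^k\eta$. Then $\hth$ acts on the array by the move
$(\ell_k)_{k\ge0}$. This sequence is nonincreasing and equals $1$ for large $k$. Summing
\eqref{e:move} twice, we get
\begin{equation}\label{e:ell}
 \ell_k=1+2\sum_{m>k}(m-k)N_m(\ell_m),\quad k\ge0.
\end{equation}

\subsection{Proof of Theorem~\ref{t:class}(i)}

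Let $c$ be a move for $\zeta$. Then $d$ is a move for $c\cdot\zeta$ if and only if $c+d$
is a move for $\zeta$. It follows that $U_k$ and $V_k$ are commuting homeomorphisms of
$\cX$, and that $U_k^mV_k^n$ performs the move with $(c_k,c_{k+1})=(m,n)$. These
$\Z^2$-actions have the same orbits for all $k$.

\begin{lem}\label{l:full}
Let $\nu$ be a probability measure invariant under $U_k$ and $V_k$ for some $k$. Let $\Phi$
be an injective Borel map, defined on a set of full measure, such that $\Phi(\zeta)$ is
always obtained from $\zeta$ by a move. Then $\Phi$ preserves $\nu$.
\end{lem}

\begin{proof}
Split the domain into countably many Borel sets on each of which $\Phi$ agrees with one
of the maps $U_k^mV_k^n$. Their images are disjoint. Hence $\nu(\Phi(A))=\nu(A)$ for every
Borel subset $A$ of the domain, and in particular the range has full measure.
\end{proof}

Consequently, neither invariance nor ergodicity for $U_k,V_k$ depends on $k$, and we simply
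call $\nu$ \emph{invariant} or \emph{ergodic}. The same argument applies to laws of
$(\zeta_1,\dots,\zeta_m)$ and to $0\le k\le m$.

For $k\ge0$, let $\cA_k$ be the $\sigma$-field of events invariant under all moves with
$c_k=0$. These moves are the powers of $V_k$, and, if $k\ge1$, they are also the powers of
$U_{k-1}$. For $\cA_k$-measurable $f$ and any move $c$,
\begin{equation}\label{e:A}
 f(c\cdot\zeta)=f(U_k^{c_k}\zeta).
\end{equation}
If $\nu$ is invariant, then $(\cA_k,U_k)$ is a measure-preserving system, which is ergodic
if $\nu$ is. For $k\ge1$ it contains $\zeta_k$, on which $U_k$ acts as the shift. Hence the
components are stationary under an invariant $\nu$, and ergodic under an ergodic one.

\begin{lem}\label{l:col}
Let $\mu$ be a stationary law on $\Omega$ and let $p$ be the probability that $0$ is a
record. Let $\nu^t$ be the law of the array under $\widehat{T^t\mu}$.
\begin{enumerate}[(i)]
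\item Almost surely, every box is a record at infinitely many times.
\item For $W\in\{U_0,V_0\}$, every bounded measurable $F$ on $\cX$ and every $n$,
\[
 \biggl|\sum_{t=0}^{n-1}\int(F\circ W-F)\,d\nu^t\biggr|\le\frac2p\|F\|_\infty.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $T$ preserves the density of records, each $(x,t)$ is a record with probability $p$.
By \eqref{e:b}, the function $b$ maps the records $(x,t)$ with $x$ fixed and $t<n$
bijectively onto the integer interval
\[
 I_x:=\bigl(b(x,n),b(x,0)\bigr].
\]
The endpoints of $I_x$ differ from those of $I_{x+1}$ by at most one.

(i) The event that $|I_x|$ stays bounded as $n\to\infty$ does not depend on $x$, and so it
is $\theta$-invariant. Suppose that it has positive probability. Conditioning on it, we
obtain a stationary law on $\Omega$ for which $\ex|I_0|/n\to0$ by bounded convergence. This
is impossible, because $\ex|I_0|/n$ is a positive constant for such a law.

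(ii) Let $\zeta^{x,j}$ be the array seen from the record $(x,t)$ with $b(x,t)=j$. For every
$x$,
\[
 \ex\sum_{j\in I_x}F(\zeta^{x,j})=p\sum_{t<n}\int F\,d\nu^t.
\]
By Proposition~\ref{p:move}, $U_0\zeta^{0,j}=\zeta^{1,j}$ for $j\in I_0\cap I_1$, and
$V_0\zeta^{0,j}=\zeta^{0,j+1}$ for $j,j+1\in I_0$. Thus $\sum_{j\in I_0}F(W\zeta^{0,j})$
differs by at most two terms from the above sum with $x=1$ when $W=U_0$, and from that with
$x=0$ when $W=V_0$.
\end{proof}

\begin{lem}\label{l:iso}
Let $\mu$ be a law on $\Omega$ invariant under $\theta$ and $T$, and let $\nu$ be the law of
the array under $\hmu$. Then $\nu$ is invariant, and it is ergodic if and only if $\mu$ is an
equilibrium law. In that case $\mu=\hmu$ on $\cI$, and $(\cI,\theta,\mu)$ is isomorphic to
$(\cA_0,U_0,\nu)$.
\end{lem}

\begin{proof}
Invariance follows from Lemma~\ref{l:col}(ii), since $\nu^t=\nu$ for all $t$. For an
$\cA_0$-measurable $f$, put $f^*(\eta):=f(\zeta^{0,j})$. By Lemma~\ref{l:col}(i), this is
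a.s.\ defined for all sufficiently negative $j$, and it does not depend on $j$. We have
\[
 f^*\circ T=f^*,\qquad f^*\circ\theta=(f\circ U_0)^*.
\]
Almost every $T$-orbit enters the set where $0$ is a record, and the first return map to
this set acts on arrays as $V_0^{-1}$. Therefore every $T$-invariant function is a.s.\ of the
form $f^*$, and $f^*=0$ $\mu$-a.s.\ if and only if $f=0$ $\nu$-a.s. This proves the assertion
on ergodicity. In the ergodic case, $f\mapsto\int f^*\,d\mu$ defines a $U_0$-invariant
probability measure on $\cA_0$ that is absolutely continuous with respect to $\nu$. Hence
$\int f^*\,d\mu=\int f\,d\nu=\int f^*\,d\hmu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}(i)]
Let $\mu$ be an equilibrium law. Then $\nu$ is invariant and ergodic by Lemma~\ref{l:iso}.
Under $\hmu$, the variable $\ell_0$ has the finite mean $1/p$, and
$\ell_0\ge2\sum_mm\zeta_m(0)$ by \eqref{e:ell}; this gives \eqref{e:mom}. The measure $\nu$
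determines $\hmu$ by Lemma~\ref{l:bij}, and $\hmu$ determines $\mu$ by the inversion formula
\begin{equation}\label{e:palm}
 \int F\,d\mu=\frac1{w_0}\int\sum_{0\le x<\ell_0}F\circ\theta^x\,d\hmu,
 \qquad w_k:=\int\ell_k\,d\hmu.
\end{equation}

Conversely, let $\nu$ be invariant and ergodic and satisfy \eqref{e:mom}. Then
$\sum_k\zeta_k(i)<\infty$ a.s.\ for all $i$, so $\nu$ is the law of the array under a
probability measure $\hmu$ on $\hO$. By Lemma~\ref{l:full}, $\hth$ preserves $\hmu$.

We claim that $w_0<\infty$. The Birkhoff sums of $N_m(\ell_m)$ under $\hth$ are the values of
$N_m$ at the Birkhoff sums of $\ell_m$, and $N_m(i)/i\to\alpha_m$ a.s. Hence $N_m(\ell_m)$ has
mean $\alpha_mw_m$ whenever $w_m<\infty$. Suppose first that $\zeta_k=0$ for $k>K$. Then
\eqref{e:ell} and descending induction give
\begin{equation}\label{e:w}
 w_k=1+2\sum_{m>k}(m-k)\alpha_mw_m,\quad k\ge0,
\end{equation}
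and $w_k\le\prod_{m>k}(1+2m\alpha_m)$. In general, replacing the components beyond the $K$th
by zero commutes with $U_0$ and $V_0$, and by Lemma~\ref{l:bij} it does not alter $\ell_0$ once
$K$ is large. Fatou's lemma yields $w_0\le\prod_m(1+2m\alpha_m)<\infty$, and then \eqref{e:w}
holds in general.

Formula \eqref{e:palm} now defines a stationary law $\mu$ on $\Omega$ whose conditioned law is
$\hmu$. To see that $T\mu=\mu$, match each record $x$ of $\eta$ with the first point at which
$\cp(S)$ reaches the level $S_x$. This is a shift-equivariant bijection between the records of
$\eta$ and those of $T\eta$. If $0$ is a record of $\eta$, let $\Theta\eta$ be $T\eta$ seen from
the record matched with $0$. By stationarity, $\Theta$ carries $\hmu$ to $\widehat{T\mu}$. The
map $\Theta$ is injective, because $S$ is recovered from $\cp(S)$ through
\[
 \max_{y\le x}S_y=\min_{y\ge x}\cp(S)(y)
\]
(the minimum is attained just before the first record to the right of $x$; compare
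\cite[Lemma~2.2]{har}), and the origin is the first point at which $S=0$. By
Proposition~\ref{p:move} and Lemma~\ref{l:full}, $\Theta$ preserves $\hmu$. Hence $T\mu=\mu$, and
$\mu$ is an equilibrium law by Lemma~\ref{l:iso}.
\end{proof}

\subsection{Proofs of Theorem~\ref{t:class}(ii) and (iii)}

\begin{proof}[Proof of Theorem~\ref{t:class}(ii)]
Let $\nu_k$ be the law of $(\zeta_1,\dots,\zeta_k)$. These laws define an increasing sequence of
factors for $U_0,V_0$, so $\nu$ is invariant and ergodic if and only if every $\nu_k$ is. For
$k=1$ this says that $\zeta_1$ is stationary and ergodic. Suppose that $\nu_k$ is invariant and
ergodic. We test $\nu_{k+1}$ against $U_k$, which fixes $\zeta_{k+1}$, and $V_k$, which shifts it.

Let $f=f(\zeta_1,\dots,\zeta_k)$ and $g=g(\zeta_{k+1})$ be bounded. The averages of
$(fg)\circ U_k^n$ converge to $\ex[f\mid\cJ_k]\,g$. Therefore $\nu_{k+1}$ is $U_k$-invariant if
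and only if
\[
 \ex[fg]=\ex\bigl[\ex[f\mid\cJ_k]\,g\bigr]
\]
for all such $f$ and $g$, which is (a). In that case, the $U_k$-invariant events are those of
$\cJ_k\vee\sigma(\zeta_{k+1})$. Since $V_k$ commutes with $f\mapsto\ex[f\mid\cJ_k]$, the last
identity shows that $V_k$ preserves $\nu_{k+1}$ as soon as it does so on this $\sigma$-field.
Hence, given (a), $\nu_{k+1}$ is invariant and ergodic if and only if (b) holds.
\end{proof}

For part (iii), we need to know that weak mixing survives a random change of time.

\begin{lem}\label{l:av}
Let $W$ be a probability-preserving transformation and $\cF$ a $\sigma$-field with
$W^{-1}\cF\subset\cF$. Let $f_0,f_1,\dots$ be uniformly bounded real random variables such that
\[
 \frac1n\sum_{j=1}^n\ex\bigl|\ex[f_0f_j\mid\cF]\bigr|\to0.
\]
Suppose that $f_0\circ W^n=f_{j_n}$ for $\cF$-measurable integers $0<j_1<j_2<\cdots$ with
$\sup_nj_n/n<\infty$ a.s. Then, for every bounded real $\cF$-measurable $h$, the product $hf_0$ is
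orthogonal to all $W$-invariant functions in $L^2$.
\end{lem}

\begin{proof}
We may assume that $|h|\le1$ and $|f_j|\le1$. Put $a_j=|\ex[f_0f_j\mid\cF]|$. Conditioning on
$\cF$ gives $|\ex[hf_0\cdot(hf_0)\circ W^n]|\le\ex[a_{j_n}]$. As the $j_n$ are distinct, we have,
for every $C>0$,
\[
 \frac1N\sum_{n=1}^N\ex[a_{j_n}]\le\frac1N\sum_{1\le j\le CN}\ex[a_j]
 +\pr\Bigl(\sup_n j_n/n>C\Bigr).
\]
Let $N\to\infty$ and then $C\to\infty$. By the mean ergodic theorem, the projection of $hf_0$ on
the invariant functions has norm zero.
\end{proof}

For $k\ge0$ and $m\ge1$ with $m\ne k$, let $\cF_{k,m}$ be generated by the components $\zeta_j$ with
$j$ between $k$ (excluded) and $m$ (included), and put
\[
 \cB_{k,m}:=\cA_k\cap\cF_{k,m}.
\]
We write $m'$ for the neighbour of $m$ on the side of $k$.

\begin{prop}\label{p:iso}
Let $\nu$ be invariant and ergodic and satisfy \eqref{e:mom}. Then $\cB_{k,m}$ is a factor of
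$(\cA_k,U_k)$, and
\begin{equation}\label{e:ce}
 \ex[f\mid\cF_{k,m}]=\ex[f\mid\cB_{k,m}]\quad\text{for bounded $\cA_k$-measurable $f$}.
\end{equation}
This factor is trivial if $|m-k|=1$, and it is an isometric extension of $\cB_{k,m'}$ if
$|m-k|\ge2$.
\end{prop}

\begin{proof}
If $m>k$, the maps $U_k$ and $V_k$ preserve $\cF_{k,m}$. If $m<k$, so do $V_{k-1}$ and $U_{k-1}$.
In either case, the first map acts on $\cA_k$ as $U_k$, and $\cA_k$ is the invariant $\sigma$-field
of the second. This proves that $\cB_{k,m}$ is a factor and that conditioning on $\cF_{k,m}$
preserves $\cA_k$-measurability, which is \eqref{e:ce}. If $|m-k|=1$, the second map acts on the
ergodic sequence $\zeta_m$ as the shift, so $\cB_{k,m}$ is trivial.

Let $|m-k|\ge2$ and suppose that the extension is not isometric. Take $f\ne0$ as in (F1), and put
$f_j=f\circ U_k^j$ and $\cF=\cF_{k,m'}$. By \eqref{e:ce}, these satisfy the first hypothesis of
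Lemma~\ref{l:av}.

Let $W$ perform the move with $c_m=0$ and $c_{m'}=1$; thus $W$ is $U_{m-1}$ or $V_m$. Then $W^n$
performs the move with $c_m=0$ and $c_{m'}=n$. Let $j_n$ be the $k$th term of this move. The terms
with indices from $m$ to $k$ are computed from \eqref{e:move} using only the components strictly
between $m$ and $k$. Hence $W$ preserves $\cF$ and $j_n$ is $\cF$-measurable. By \eqref{e:A},
$f\circ W^n=f_{j_n}$.

The right-hand side of \eqref{e:move} is nonnegative at every index at which $c$ is. A move with
$c_m=0$ and $c_{m'}=1$ is therefore strictly increasing as the index goes from $m$ to $k$. Applied to
$W^n\zeta$, this gives $j_{n+1}>j_n$ for $n\ge0$. Moreover, $\sup_{i\ge1}N_l(i)/i<\infty$ a.s.\ for
each $l$ by the ergodic theorem, so $\sup_nj_n/n<\infty$ a.s.\ by \eqref{e:move}.

All hypotheses of Lemma~\ref{l:av} are thus met. Since $\zeta_m$ is $W$-invariant, we obtain
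$\ex[fh\,g(\zeta_m)]=0$ for all bounded $g$ and all bounded $\cF$-measurable $h$. But $f$ is
measurable with respect to $\cF_{k,m}=\cF\vee\sigma(\zeta_m)$. Hence $f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}(iii)]
We have $\cJ_k=\cB_{k+1,1}$, on which $V_k$ acts as $U_{k+1}$ by \eqref{e:A}. By
Proposition~\ref{p:iso}, the chain
$\cB_{k+1,k}\subset\cB_{k+1,k-1}\subset\dots\subset\cB_{k+1,1}$ starts from the trivial factor and
consists of $k-1$ isometric extensions.
\end{proof}

\section{Proofs of Theorem~\ref{t:main}, Corollaries~\ref{c:wm} and \ref{c:ind}, and
Proposition~\ref{p:counter}}\label{s:main}

After the proofs, we add two remarks, on the height of $\cI$ and on the speeds of solitons.

\subsection{Proofs of Theorem~\ref{t:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\nu$ be the law of the array under $\hmu$. By Proposition~\ref{p:iso}, the factor
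$\cB_{k,\infty}:=\bigvee_{m>k}\cB_{k,m}$ is distal. Martingale convergence extends \eqref{e:ce} to
$m=\infty$, with $\cF_{k,\infty}:=\sigma(\zeta_j,\,j>k)$.

(i) As $\cF_{0,\infty}$ is the whole $\sigma$-field, we have $\cA_0=\cB_{0,\infty}$. If $\zeta_k=0$
for $k>K$, then $\cA_0=\cB_{0,K}$, which has height at most $K-1$. Now apply Lemma~\ref{l:iso}.

(ii) Stationarity and ergodicity were noted after \eqref{e:A}. Let $\cD$ be the maximal distal factor
of $\zeta_k$. Take $m=\infty$, or $m=1$ if $k\ge2$. Let $f=f(\zeta_k)$ be bounded with
$\ex[f\mid\cD]=0$. By (F2), applied in $(\cA_k,U_k)$, and by \eqref{e:ce},
\[
 \ex[f\mid\cF_{k,m}]=\ex[f\mid\cB_{k,m}]=0.
\]
The same holds for the product of $f$ with any bounded $\cD$-measurable function. Hence
$\ex[f\mid\cF_{k,m}\vee\cD]=0$, which is the conditional independence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:wm}]
If $\theta$ is weakly mixing, its distal factor $\cI$ is trivial. Thus, under either hypothesis, both
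$\theta$ and $T$ are ergodic. Their eigenspaces are then one-dimensional, and since they commute, they
have the same eigenfunctions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ind}]
By Theorem~\ref{t:main}(ii), each $\zeta_k$ is independent of $(\zeta_j)_{j>k}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:counter}}

The example has shifted and scaled geometric runs. Such laws appear in \cite{cs2} as invariant
measures of the ultra-discrete Toda lattice; we observe that they contradict the conjecture.

\begin{proof}[Proof of Proposition~\ref{p:counter}]
Let $\xi$ be a stationary two-state Markov chain with positive transition probabilities and density
of balls less than $1/2$. Its law is $T$-invariant \cite{hmo}. Let $\Lambda$ be the operation, defined
up to a shift, that replaces each run of length $n$ by one of length $3n-2$. Let $\mu$ be the law of
the stationary version of $\Lambda\xi$; it is carried by $\Omega$. Under $\mu$, the value of a box and
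its position in its run modulo $3$ form an irreducible Markov chain with six states. This chain is
aperiodic, since it has cycles of lengths $2$ and $3$.

Let $Q_j$ be the lengths of the successive runs of balls in a configuration, and let $E_j$ be the
length of the run of empty boxes after the $j$th of them. By \eqref{e:T}, the lengths after one step
are
\[
 Q_j'=\min\Bigl\{E_j,\,\max_{i\le j}\Bigl(\sum_{l=i}^jQ_l-\sum_{l=i}^{j-1}E_l\Bigr)\Bigr\},
 \qquad E_j'=E_j-Q_j'+Q_{j+1}.
\]
These formulas commute with $n\mapsto3n-2$, so $T\Lambda\xi=\Lambda T\xi$ up to a shift. The stationary
laws $T\mu$ and $\mu$ therefore agree on $\theta$-invariant events, and hence coincide.

Under $\hmu$, consider the events
\[
 A=\{\zeta_1(0)>0\},\qquad
 B=\{\zeta_k(0)=0\text{ for all }k\ge2,\ \zeta_4(1)>0\}.
\]
Both have positive probability: $A$ occurs if the excursion after record $0$ is $10$, and $B$ occurs
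if that excursion is empty and the next is $11110000$. On $A\cap B$, Lemma~\ref{l:bij} shows that
$\ell_k=1$ for all $k\ge1$, and it follows that the excursions after the records $0$ and $1$ are both
nonempty. Then $S$ has local maxima at the heights $0$ and $1$. But the heights of all local maxima are
congruent modulo $3$, because $Q_j\equiv E_j\equiv1$. Hence $\hmu(A\cap B)=0$, and the components are not
independent.

Finally, the number of slots in each run is a multiple of $3$. The sequence $\zeta_1$, which is a.s.\
nonzero, is therefore supported on one residue class modulo $3$, and it is not weakly mixing.
\end{proof}

\subsection{Two remarks}

\begin{rem}\label{r:sharp}
For every $K\ge2$, there is an equilibrium law with solitons of size at most $K$ for which $\cI$
contains the skew shift on the $(K-1)$-dimensional torus, a system of height $K-1$.

Define linear forms on $\Z^2$ by $L_0(m,n)=m$, $L_1(m,n)=n$ and $L_{k+1}=4L_k-L_{k-1}$. Each maps onto
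$\Z$ and no two are proportional, so $\sum_{k=0}^Kq_kL_k^{K-1}=0$ for some nonzero integers $q_k$. Fix
an irrational $\beta$. Consider the tuples $P=(P_0,\dots,P_K)$ of polynomial sequences $\Z\to\R/\Z$
with leading terms $q_k\beta i^{K-1}$ such that $\sum_kP_k\circ L_k=0$. They form a nonempty compact
set on which $\Z^2$ acts by shifting $P_k$ by $L_k$. Choose an ergodic invariant measure on it. Each
$P_k$ is then a uniquely ergodic skew shift of entropy zero. By Krieger's generator theorem (see
\cite{gla}), it is coded isomorphically by a sequence $\gamma_k\in\{0,1\}^\Z$. Put $e_0=e_1=0$ and, for
$1\le k\le K$,
\[
 e_{k+1}=4e_k-e_{k-1}+2\gamma_k(e_k),\qquad
 \zeta_k(i)=1+\gamma_k(e_k+i+1)-\gamma_k(e_k+i),
\]
with $\zeta_k=0$ for $k>K$. If $c$ is a move for $\zeta$, then $e+c$ obeys the same recursion as $e$.
Hence $P\mapsto\zeta$ carries the $\Z^2$-action to that of $U_0,V_0$, and Theorem~\ref{t:class}(i) gives
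an equilibrium law. The array determines the sequences $\gamma_k(e_k+\cdot)$, then the $e_k$, and then
$P$. Thus $P_0$ generates a factor of $(\cA_0,U_0)$.
\end{rem}

\begin{rem}
The formula for the speeds of solitons, obtained in \cite{fnrw} for independent components with
i.i.d.\ entries, holds for every equilibrium law. Fix $v\in\R$. Under $\hmu$, let $c^t$ be the move from
the record $(0,0)$ to the first record of $\eta^t$ to the right of $vt$. By Lemma~\ref{l:iso}, the
origin is a record at a fraction $1/w_0$ of all times. The density of slots is $T$-invariant by
\eqref{e:b}, and so equals $w_1/w_0$ a.s. Hence $c^t_0/t\to v$ and $c_1^t/t\to(w_1v-1)/w_0$ in
probability. Induction based on \eqref{e:move} and \eqref{e:w} then gives
\[
 \frac{c_k^t}{t}\to\frac{w_kv-s_k}{w_0},\qquad
 s_k:=k+2\sum_{1\le m<k}(k-m)\alpha_ms_m.
\]
At time $t$, the solitons counted by $\zeta_k(i)$ lie in the excursion after the last record with
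$c_k\le i$. The position of this record, divided by $t$, therefore tends to $s_k/w_k$ in probability.
\end{rem}

\section{Proof of Theorem~\ref{t:conv}}\label{s:conv}

Throughout the section, $\mu$ is a stationary ergodic law on $\Omega$, and $\nu^n$ is the law of the
array under $\widehat{T^n\mu}$.

\subsection{Reduction to the components}

Under $\hmu$ the excursions form a stationary ergodic sequence. The pair $(\Psi^k\eta,\zeta_k)$ is a
concatenation of blocks, one for each excursion, of mean length $w_k\le w_0$. As in \eqref{e:palm}, it
has a stationary ergodic version, whose law we denote by $\mu_k$. The second marginal of $\mu_k$ is
$\lambda_k$. Under $\mu_k$, the origin is a record of the first coordinate with probability $1/w_k$, and
conditioning on this event gives back the law of the pair under $\hmu$.

By Lemma~\ref{l:step}, the pair attached to $T^n\eta$ is a shift of $(T^n\Psi^k\eta,\zeta_k)$. A
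stationary law is determined by its values on shift-invariant events, so the measure attached to
$T^n\mu$ is $(T^n\times\mathrm{Id})\mu_k$. Let $(\xi,z)$ have the law $\mu_k$. For bounded measurable $f$
and $G$, we obtain
\begin{equation}\label{e:pair}
 \int f(\zeta_k)\,G(\zeta_{k+1},\zeta_{k+2},\dots)\,d\nu^n=w_k\,\ex[f(z)G_n],
\end{equation}
where $G_n$ is the value of $G$ at the array of $T^n\xi$ if $0$ is a record of $T^n\xi$, and is zero
otherwise. In particular,
\begin{equation}\label{e:dom}
 \nu^n(\zeta_k\in\cdot\,)\le w_0\lambda_k\quad\text{for all $n$ and $k$}.
\end{equation}

Let $\alpha_k$ now denote the mean of one entry under $\lambda_k$. Then $N_k(\ell_k)$ has mean
$\alpha_kw_k$ under $\hmu$, so \eqref{e:ell} gives \eqref{e:w} and $\sum_kk\alpha_k<\infty$. Suppose that
the $\lambda_k$ are weakly mixing. The product of an ergodic system with a weakly mixing one is ergodic.
Hence, by Theorem~\ref{t:class}, $\nu^*:=\bigotimes_k\lambda_k$ corresponds to a unique equilibrium law
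$\mu^*$.

The system \eqref{e:w} has only one bounded solution. Indeed, the difference of two of them vanishes
for $k\ge K$ as soon as $2\sum_{m>K}m\alpha_m<1$, and then for all $k$ by descending induction. Thus
$\mu$ and $\mu^*$ have the same value of $w_0$.

\begin{lem}\label{l:red}
Let $\mu_1',\mu_2',\dots$ be convex combinations of the laws $T^n\mu$. If the laws of the array under
$\widehat{\mu_j'}$ converge weakly to $\nu^*$, then $\mu_j'$ converges weakly to $\mu^*$.
\end{lem}

\begin{proof}
By \eqref{e:dom}, condition \eqref{e:zero} fails with probability at most
$(m'-m)w_0\sum_{k>K}\alpha_k$ under each of these laws and under $\nu^*$. By Lemma~\ref{l:bij}, any
finitely many excursions therefore converge jointly in law. The mean of $\ell_0$ is $w_0$ for each $j$
and in the limit, so $\ell_0$ is uniformly integrable. We may thus pass to the limit in \eqref{e:palm}
for every $F$ that depends on finitely many boxes.
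\end{proof}

\subsection{Proof of Theorem~\ref{t:conv}}

\begin{proof}[Proof of Theorem~\ref{t:conv}(i)]
The averages $N^{-1}\sum_{n<N}\nu^n$ are tight by \eqref{e:dom}. Any limit point $\nu$ is invariant, by
Lemma~\ref{l:col}(ii) and the continuity of $U_0$ and $V_0$. The law of $\zeta_k$ under $\nu$ is then
stationary and dominated by $w_0\lambda_k$, so it equals the ergodic law $\lambda_k$. The same is true
under almost every measure in the ergodic decomposition of $\nu$. By Theorem~\ref{t:class}(i) and
Corollary~\ref{c:ind}, almost all of these measures equal $\nu^*$. Hence, by Lemma~\ref{l:red},
\begin{equation}\label{e:ces}
 \frac1N\sum_{n<N}T^n\mu\to\mu^*.
\end{equation}

We check that $\mu^*$ is ergodic for $\theta$ alone, that is, that $\hth$ is ergodic for $\nu^*$. Apply
Lemma~\ref{l:av} with $W=\hth$, $\cF=\cF_{k,\infty}$ and $f_j=f(\theta^j\zeta_k)$, where $f$ is bounded
with mean zero. Here $j_n$ is the position of record $n$ in $\Psi^k\eta$, which is
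$\cF_{k,\infty}$-measurable. The first hypothesis of the lemma holds because $\zeta_k$ is weakly mixing
and independent of $\cF$. We conclude that a $\hth$-invariant function measurable with respect to
$\cF_{k-1,\infty}$ is measurable with respect to $\cF_{k,\infty}$. By induction and Kolmogorov's zero-one
law, it is constant.

Let $F$ be continuous on $\{0,1\}^\Z$ and let $\varepsilon>0$. Suppose that the set $D$ of $n$ with
$\int F\,dT^n\mu>\int F\,d\mu^*+\varepsilon$ has positive upper density. By \eqref{e:ces}, some limit
point of the averages of $T^n\mu$ over $D\cap[0,N)$ is dominated by a multiple of $\mu^*$. It is
stationary and differs from $\mu^*$, which contradicts ergodicity. A diagonal argument over countably
many $F$ and $\varepsilon$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conv}(ii)]
Let $f$ be bounded with $\int f\,d\lambda_k=0$. Let $G$ be bounded and depend only on entries
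$\zeta_j(i)$ with $|i|\le m$. It suffices to show that \eqref{e:pair} tends to zero. Indeed, splitting
off $\zeta_1,\zeta_2,\dots$ in turn then gives $\nu^n\to\nu^*$, and Lemma~\ref{l:red} applies.

Fix $L$ and put $\cG_L=\sigma(\xi_x,\,x\le-L)$. Define $x_0=-L$ and
\[
 x_{n+1}=x_n+\ind\{\text{$x_n$ is a record of $T^n\xi$}\}.
\]
The restriction of a configuration to $(-\infty,x]$ determines that of its image under $T$. If $x$ is a
record, it also determines the value of the image at $x+1$, which is $0$. By induction, $x_n$ and the
restriction of $T^n\xi$ to $(-\infty,x_n]$ are $\cG_L$-measurable. By Lemma~\ref{l:col}(i), applied to
$\xi$, we have $x_n\to\infty$ a.s.

Let $H_n$ be the event that $T^n\xi$ has at least $m+1$ records in $(0,x_n]$. Then $G_n\ind_{H_n}$ is
$\cG_L$-measurable. Given that $0$ is a record of $T^n\xi$, the position of record $m+1$ has mean
$(m+1)w_k$. Hence, for every $y>0$,
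\[
 \pr(G_n\ne0,\ H_n^c)\le\pr(x_n<y)+\frac{m+1}{y},
\]
and the left-hand side tends to zero as $n\to\infty$. It follows that
\[
 \limsup_{n\to\infty}\bigl|\ex[f(z)G_n]\bigr|\le\|G\|_\infty\,\ex\bigl|\ex[f(z)\mid\cG_L]\bigr|.
\]
The right-hand side tends to zero as $L\to\infty$, by reverse martingale convergence and (F3). This proves
(ii).

It remains to treat a Markov chain of order $m$ as in the statement. Call a record $x$ special if the
boxes $x-m+1,\dots,x$ are empty. Special records exist, since a run of $m$ empty boxes continues for any
given number of steps with positive probability. By the strong Markov property, they cut the configuration
into i.i.d.\ pieces of finite mean length, and a piece consists of one empty box with positive
probability. Thus $\lambda_k$ is the stationary version of a concatenation of i.i.d.\ words of finite mean
length, in which length one occurs. It is a factor of the Markov chain that records the current word and
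the position in it. This chain is irreducible, aperiodic and positive recurrent, so it has the Kolmogorov
property, and so does $\lambda_k$.
\end{proof}

\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{subsection}{0}

A nonempty word is an excursion exactly when it has the form
\begin{equation}\label{e:word}
 w=1^{p_1}0^{q_1}\cdots1^{p_n}0^{q_n},\qquad p_j,q_j\ge1,
\end{equation}
where the partial sums of the $p_j-q_j$ are nonnegative and the total sum is zero. Deleting the first box
of every run turns $w$ into
\[
 w'=1^{p_1-1}0^{q_1-1}\cdots1^{p_n-1}0^{q_n-1}.
\]
The differences $p_j-q_j$ are unchanged, so a word of the form \eqref{e:word} is an excursion if and only if
$w'$ is. Note also that, in a two-sided concatenation of excursions separated by single zeros, the records
are exactly these zeros.

\subsection{Proof of Lemma~\ref{l:bij}}

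The map $\Psi$ keeps the records and replaces each nonempty excursion $w$ by $w'$, which gives the first
assertion. By \eqref{e:gap}, $\eta$ is recovered from $(\Psi\eta,\zeta_1)$ by inserting alternating boxes.
This insertion can be performed for any element of $\hO$ and any sequence $\zeta_1$. The word produced between
two former records is empty or of the form \eqref{e:word}, and hence is an excursion. Thus
$\eta\mapsto(\Psi\eta,\zeta_1)$ is a bijection from $\hO$ onto $\hO\times\{0,1,\dots\}^\Z$.

Fix $m\le0\le m'$ and consider the excursions between the records $m$ and $m'$. They are all empty in
$\Psi^k\eta$ for large $k$, because $\Psi$ shortens nonempty excursions. They are all empty in $\Psi^{k-1}\eta$
if and only if they are so in $\Psi^k\eta$ and $\zeta_k(i)=0$ for $m\le i<m'$. This proves the criterion
\eqref{e:zero}. Under that condition, the excursions of $\eta$ are obtained from empty ones by inserting
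finitely many entries of $\zeta_K,\dots,\zeta_1$ in turn. This gives the last assertion, the injectivity of
$\eta\mapsto\zeta$, and the finiteness of $\sum_k\zeta_k(i)$.

Finally, take an array for which these sums are finite, and insert $\zeta_K,\dots,\zeta_1$ into the empty
configuration. For fixed $m$ and $m'$, the excursions between the records $m$ and $m'$ do not depend on $K$ once
\eqref{e:zero} holds. The limit as $K\to\infty$ is an element of $\hO$ with the given array.\qed

\subsection{Proof of Lemma~\ref{l:step}}

The two rules \eqref{e:b} are compatible if, from time $t$ to time $t+1$, the indicator that $x$ is a slot
increases by
\[
 \ind\{\text{$(x-1,t)$ is a record}\}-\ind\{\text{$(x,t)$ is a record}\}.
\]
If neither box is a record, both are flipped; if both are, they stay empty. If only $x-1$ is a record, the pair
changes from $01$ to $00$. If only $x$ is, it changes from $00$ to $10$. Hence $b$ exists.

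Let $x<x'$ be consecutive records of $\eta^t$, with numbers $y<y'$. By \eqref{e:next}, the slots of $\eta^{t+1}$
with these numbers are the empty boxes $x+1$ and $x'+1$. We compare the two configurations between the slots $y$
and $y'$. There is nothing to prove if $x'=x+1$. Otherwise, write the excursion between $x$ and $x'$ as in
\eqref{e:word}. The boxes $x+1,\dots,x'+1$ of $\eta^{t+1}$ read
\[
 0^{p_1}1^{q_1}\cdots0^{p_n}1^{q_n}00.
\]
The slots with numbers strictly between $y$ and $y'$ therefore spell $w'$ with $0$ and $1$ exchanged. Since $y$
and $y'$ are consecutive records of $\Psi\eta^t$, this proves $\Psi\eta^{t+1}=T\Psi\eta^t$.

The boxes between the slots $y$ and $y'$ that are not slots are the same at the two times, except that $x+1$ is
replaced by $x'$. Hence $g_y$ decreases by one and $g_{y'-1}$ increases by one. If $w'$ is empty, these changes
cancel. Otherwise $w'$ begins with $1$ and ends with $0$, so at time $t$ the number $g_y$ is odd and $g_{y'-1}$ is
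even, by \eqref{e:gap}. In both cases \eqref{e:comp} is unchanged.\qed

\end{document}
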